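\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}\newcommand{\bs}{\boldsymbol}\newcommand{\pl}{\partial}
\newcommand{\bT}{\mathbf T}\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}\newcommand{\ff}{\mathbf f}\newcommand{\cc}{\mathsf c}
\newcommand{\Hf}{\mc H_{\rm fin}}\newcommand{\WP}{{\rm WP}}\newcommand{\id}{{\rm id}}
\newcommand{\Dir}{\mathfrak D}

\title{Annuli of finite energy in Liouville CFT}
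\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baverez, Guillarmou, Kupiainen and Rhodes represented Segal's semigroup of analytic annuli on the Hilbert space of Liouville conformal field theory, and proved that amplitudes are differentiable in their boundary parametrisations. We determine exactly which annuli act by bounded operators. For an arbitrary annulus, whose boundaries may be rough and may touch, we compute the operator norm in terms of the modulus and of a Dirichlet energy of winding. The annuli of finite energy form a semigroup, and the representation extends to it. We deduce that Segal's amplitudes extend to Weil--Petersson boundary parametrisations, that they depend real-analytically on these in the Hilbert space norm, and that they are singular measures for all other parametrisations. The norm formula holds in every unitary highest weight module of the Virasoro algebra.
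\end{abstract}

\maketitle

\section{Introduction}

\subsection{Liouville conformal field theory and Segal's amplitudes}
On a Riemannian surface $\Sigma$ with scalar curvature $K$, Liouville conformal field theory (CFT) is given by the formal measure
\[\exp\Big(-\frac1{4\pi}\int_\Sigma\big(|d\phi|^2+QK\phi+4\pi\mu e^{\gamma\phi}\big)\Big)D\phi,\qquad \gamma\in(0,2),\quad Q=\frac\gamma2+\frac2\gamma,\quad\mu>0 .\]
It goes back to Polyakov \cite{Pol} and was made rigorous in \cite{DKRV,GRV}. Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV2} showed that it obeys Segal's axioms \cite{Seg}. A surface with $b$ analytically parametrised boundary circles has an \emph{amplitude} in $\mc H^{\otimes b}$, and gluing surfaces amounts to composing amplitudes. The Hilbert space $\mc H=L^2(\mu_0)$ carries two commuting Virasoro algebras $(\bL_n)$ and $(\tilde\bL_n)$ with central charge $c_{\rm L}=1+6Q^2$. The Hamiltonian is $\bH=\bL_0+\tilde\bL_0$. We write $\mc D(\mc Q)$ for its form domain, $\Hf$ for the dense space of vectors with bounded spectral support, and
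\[\bH_{w}=\sum_n\big(w_n\bL_n+\bar w_n\tilde\bL_n\big)\qquad\text{if } w(z)=-\sum_nw_nz^{n+1}.\]

The dependence on the parametrisations is governed by the semigroup of annuli of Segal and Neretin \cite{Seg,Ner1}. In \cite{BGKR}, Baverez, Guillarmou, Kupiainen and Rhodes attach a Feynman--Kac operator $\bT_f$ to each smooth univalent map $f$ that fixes $0$ and sends the closed unit disk into the open disk $\D$. For $f$ holomorphic across $\T=\pl\D$, they prove that $\bT_f$ is bounded and differentiable in $f$. They deduce that amplitudes, as functionals on $\mc D(\mc Q)^{\otimes b}$, are differentiable under analytic changes of the parametrisations. These results underlie the construction of conformal blocks in \cite{BGKRX}, and have analogues in the boundary and imaginary theories \cite{GRW,XX}.

On the algebraic side, Henriques and Tener \cite{HT} integrated all unitary positive energy Virasoro modules to holomorphic representations of the semigroup of annuli with smooth, possibly touching, boundaries. For circle diffeomorphisms, smoothness was relaxed to $H^s$ with $s>3$ in \cite{CDIT}. Radnell, Schippers and Staubach \cite{RSS} have argued that the natural regularity for CFT is much lower, namely the Weil--Petersson (WP) class. Here a bounded univalent map $f$ on $\D$ is called WP if $f(\D)$ is a quasidisk and $\log f'$ lies in the Dirichlet space $\Dir$.

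In this paper we find the exact range of the theory. Let $\iota(z)=1/\bar z$. An \emph{annulus} is a pair $\ff=(g,f)$ of univalent maps $\D\to\C$ fixing $0$ such that $f(\D)$ and $\iota g(\D)$ are disjoint. The region between these two disks has incoming boundary $f$ and outgoing boundary $g^*:=\iota\circ g\circ\iota$. The annulus is \emph{thick} if the disks have disjoint closures, and \emph{analytic} if $f$ and $g$ are univalent near $\overline\D$. Define the winding function $\vartheta_f$ on $f(\D)$ by
\[\vartheta_f\circ f=-{\rm Im}\,\Lambda_f,\qquad \Lambda_f(z)=\log\frac{zf'(z)}{f(z)},\quad\Lambda_f(0)=0 .\]
With the convention $\inf\emptyset=\infty$, the \emph{energy} of $\ff$ is
\begin{equation}\label{energy}
\mc E(\ff)=\inf\Big\{\frac1{2\pi}\int_\C|\nabla\vartheta|^2\ \Big|\ \vartheta\in H^1(\hat\C),\ \vartheta=\vartheta_f\text{ on }f(\D),\ \vartheta=-\vartheta_g\circ\iota\text{ on }\iota g(\D)\Big\}.
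\end{equation}
Let $1/\tau(\ff)$ be the same infimum with prescribed values $1$ and $0$. Thus $\tau\in[0,\infty)$ is the modulus, equal to $t$ for $\{e^{-t}<|z|<1\}$. We set
\[I(\ff)=\mc E(\ff)+\log|f'(0)g'(0)|+\tau(\ff).\]

Let $\mc U$ be the semigroup of \emph{all} univalent maps $f:\D\to\D$ with $f(0)=0$. We identify $f\in\mc U$ with the annulus $(\id,f)$. The Feynman--Kac formula for $\bT_f$ makes sense on all of $\mc U$ (Definition \ref{defT}). Let $\mc S_\WP\subset\mc U$ be the set of WP maps with $\overline{f(\D)}\subset\D$.

\begin{theorem}[Holomorphic annuli]\label{th1}
The following hold.

\noindent 1) On $\mc U$ one has $\bT_{f_1\circ f_2}=\bT_{f_1}\circ\bT_{f_2}$ and
\begin{equation}\label{norm}
\|\bT_f\|_{\mc H\to\mc H}=\exp\Big(-\frac{Q^2}2\tau(f)+\frac{c_{\rm L}}{12}I(f)\Big)\in(0,\infty].
\end{equation}
In particular $\bT_f$ is bounded if and only if $\mc E(f)<\infty$.

\noindent 2) If $\bT_f$ is bounded then $f$ is WP. The converse holds when $\overline{f(\D)}\subset\D$.

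\noindent 3) The set $\mc S_\WP$ is open in the chart $\log f'\in\Dir$, and for every $m\ge0$ the map $\bT:\mc S_\WP\to\mc L(\mc H,\mc D(\bH^m))$ is real-analytic. Its derivative in the direction $\dot f=v$ is the bounded extension of $-\bT_f\bH_{v/f'}$ from $\Hf$.
\end{theorem}

Part 3) strengthens \cite[Theorem 1.1]{BGKR} in the class of maps, in the regularity of the dependence and in the operator topology. The converse in 2) can fail when the boundaries touch, even for $C^{1,\alpha}$ curves (Remark \ref{example}).

For a general annulus we define in \eqref{defTT} a sesquilinear form $\bT_\ff$ on $\Hf$, which agrees with $\bT_f$ when $\ff=(\id,f)$. We write $\propto$ for equality up to a positive constant.

\begin{theorem}[The semigroup of annuli]\label{th2}
The following hold.

\noindent 1) Formula \eqref{norm} holds for $\bT_\ff$ and every annulus $\ff$. If $\ff$ is thick and analytic, then $\bT_\ff$ is proportional to its Segal amplitude.

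\noindent 2) The annuli of finite energy are stable under gluing, and $\bT_{\ff_1}\bT_{\ff_2}\propto\bT_{\ff_1\#\ff_2}$.

\noindent 3) A thick annulus has finite energy if and only if both of its maps are WP. On such annuli, $\ff\mapsto\bT_\ff\in\mc L(\mc H)$ is real-analytic in $(\log g',\log f')\in\Dir^2$.

\noindent 4) The welding pair $\ff$ of a quasisymmetric homeomorphism of $\T$ has finite energy if and only if the homeomorphism is in the Weil--Petersson group $\WP(\T)$. The operators $\bT_\ff/\|\bT_\ff\|$ form a strongly continuous unitary representation of $\WP(\T)$.
\end{theorem}

The norm formula comes from Proposition \ref{chiral}, which holds in every unitary highest weight module. In the same generality, the projective representation of ${\rm Diff}_+(\T)$ extends to $\WP(\T)$ (Corollary \ref{group}).

We turn to general surfaces. A \emph{rigged surface} $S$ is a closed Riemann surface with marked points and $b\geq1$ topological embeddings $\zeta_j$ of $\overline\D$. Their images are disjoint and avoid the marked points, and each $\zeta_j$ is holomorphic (incoming) or antiholomorphic (outgoing) in $\D$. Let $\Sigma$ be the complement of the disks $\zeta_j(\D)$. The marked points carry weights, which we always assume to satisfy the Seiberg bounds $\alpha_i<Q$ and $\sum_i\alpha_i>Q\chi(\Sigma)$. In Definition \ref{defA} we extend Segal's amplitude to all rigged surfaces, as a measure $\mc A_S$ defined up to a positive constant. When it has an $L^2$ density, $\hat{\mc A}_S$ denotes the positive multiple of norm one.

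Suppose that the $\zeta_j$ are analytic and incoming. Let ${\rm Hol}_\varepsilon$ be the Banach space of bounded holomorphic functions on $\{(1+\varepsilon)^{-1}<|z|<1+\varepsilon\}$. For $\bs\eta\in{\rm Hol}_\varepsilon^b$ near the identity, let $S\cdot\bs\eta$ be the surface with boundary parametrisations $\zeta_j\circ\eta_j|_\T$, refilled with disks. These are the deformations studied in \cite{BGKR}. For $\mathbf k\in\mc S_\WP^b$, let $S\cdot\mathbf k$ have the maps $\zeta_j\circ k_j$. Every surface with incoming WP boundaries is of this last form.

\begin{theorem}[Segal amplitudes]\label{th3}
The following hold.

\noindent 1) If all the $\zeta_j$ are WP, then $\mc A_S\in\mc H^{\otimes b}$. Otherwise $\mc A_S$ is a non-zero measure that is singular with respect to $\mu_0^{\otimes b}$.

\noindent 2) Let $S$ have analytic incoming boundaries. The maps $\bs\eta\mapsto\hat{\mc A}_{S\cdot\bs\eta}$ and $(\bs\eta,\mathbf k)\mapsto\hat{\mc A}_{S\cdot\bs\eta\cdot\mathbf k}$ are real-analytic with values in $\mc H^{\otimes b}$. At $S\cdot\mathbf k$, the derivative in the direction $\dot k_j=v_j$ is
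\begin{equation}\label{ward}
-\Pi\sum_{j=1}^b\hat{\mc A}\circ\bH^{(j)}_{v_j/k_j'},
\end{equation}
where $\bH^{(j)}$ acts on the $j$-th factor, each term extends to a bounded functional, and $\Pi$ is the orthogonal projection onto $\hat{\mc A}^\perp$. The same holds at $S\cdot\bs\eta$, with $\eta_j$ in place of $k_j$.

\noindent 3) Let $S_1,S_2$ have WP boundaries. Glue some incoming circles of $S_1$ to outgoing circles of $S_2$, leaving at least one circle free. Then $\mc A_{S_1}\circ\mc A_{S_2}\propto\mc A_{S_1\#S_2}$.
\end{theorem}

The projection $\Pi$ takes the place of the anomaly term of \cite[Theorem 1.2]{BGKR}. We do not treat the gluing of two rough circles of the same surface, nor a metric normalisation of rough amplitudes.

The proofs use the spectral decomposition of \cite{GKRV1,BGKRV}, and \cite[Theorem 1.1]{BGKR} as an input. The main step is to follow an annulus along its equipotentials. Along this path the sharp energy inequality of Fewster and Hollands \cite{FH} is saturated at every time, which gives the exact norm. Analyticity then follows because the left and right Virasoro actions can be bounded separately.

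The energy \eqref{energy} is modelled on the work of Viklund and Wang \cite{VW}, and Step 2 of Lemma \ref{chain} is the smooth case of their energy duality. For the welding pair of a curve, $2I$ is the Loewner energy \cite{TT,Wa}. For thick annuli, $I$ is closely related to the two-loop potential of Luo and Maibach \cite{LM}. Highest weight matrix elements of smooth diffeomorphisms, which appear in Lemma \ref{curve}, were studied by Neretin \cite{Ner2}. Lemma \ref{FH} is the analogue for univalent maps of a quasi-invariance theorem of Fan and Sung \cite{FS} for circle homeomorphisms.

\section{Background}

Throughout, $\int_\T$ is taken against $d\theta/2\pi$, and $E_A(\vartheta)=\frac1{2\pi}\int_A|\nabla\vartheta|^2$. For $0<r<1$ we put $f_r=f(r\,\cdot)$ and $\ff^r=(g_r,f_r)$, except in Section \ref{sec31}, where $f_t$ denotes a Loewner chain. The annulus $\ff^r$ is always thick and analytic. The norm of $\Dir$ is $\|\phi\|^2=|\phi(0)|^2+\frac1\pi\int_\D|\phi'|^2$.

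\subsection{Geometric background}\mbox{}

\noindent\textbf{Weil--Petersson maps.} Write $-\log\frac{f(z)-f(w)}{z-w}=\sum_{m,n\ge0}b_{mn}z^mw^n$, and let $G_f=(\sqrt{mn}\,b_{mn})_{m,n\ge1}$ be the Grunsky operator. We use two known facts.
\begin{itemize}
\item[(W1)] A bounded univalent map $f$ is WP if and only if $\|G_f\|<1$ and $G_f$ is Hilbert--Schmidt \cite[Ch.~9]{Pom}, \cite[Ch.~2]{TT}.
\item[(W2)] Call $(g,f)$ a \emph{welding pair} of $\psi=(g^*)^{-1}\circ f|_\T$ if its two disks are the two sides of a Jordan curve. Then $f$ is WP if and only if $g$ is, and the resulting homeomorphisms form the group $\WP(\T)$. With the normalisation $g'(0)=1$, this is a topological group for the topology given by $(\log g',\log f')\in\Dir^2$. Analytic diffeomorphisms are dense in it \cite{TT,Sh}.
\end{itemize}

\noindent\textbf{Gluing annuli.} Let $\ff_i=(g_i,f_i)$ be annuli whose maps have quasidisk images. Weld $\hat\C\setminus f_1(\D)$ to $\hat\C\setminus\iota g_2(\D)$ by $f_1(z)\sim g_2^*(z)$ for $z\in\T$. Uniformise the resulting sphere by a map $\Psi$ that fixes the point $\infty$ of the first piece and the point $0$ of the second. Then $\ff_1\#\ff_2=((\Psi\circ g_1^*)^*,\Psi\circ f_2)$. It is defined up to a dilation of the plane. For welding pairs, $\#$ is the composition of homeomorphisms.

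\subsection{Highest weight modules}
Let $V$ be an irreducible unitary Virasoro module with central charge $\cc>0$, highest weight $h\ge0$ and unit highest weight vector $e_h$. Let $\mc V$ be its completion and $\mc V^\infty=\bigcap_m\mc D(L_0^m)$. For $X=\sum X_nz^n$ set $L(X)=\sum X_nL_n$. This is defined on $V$ if $X$ has finitely many negative powers. It is defined on $\mc V^\infty$ if $X\in C^\infty(\T)$, and its formal adjoint is then $L(\bar X)$. The pull-back by $f$ of the vector field $Xz\pl_z$ corresponds to $X^f=(X\circ f)f/(zf')$. For a circle diffeomorphism $e^{i\theta}\mapsto e^{i\psi(\theta)}$ this reads $X^\psi=(X\circ\psi)/\psi'$.

\smallskip\noindent\textbf{Coordinate changes.} The $L_n$ with $n\ge0$ preserve the finite dimensional spaces $\{L_0\le N\}$. They integrate to a representation $R$ on $V$ of the group of germs $f$ with $f(0)=0\neq f'(0)$, equipped with a choice of $\log f'(0)$. Another choice changes $R(f)$ by a phase. On $\{L_0\le N\}$, the operator $R(f)$ is a holomorphic function of a finite jet of $f$. One has $R(rz)=r^{L_0}$, $R(f)e_h=f'(0)^he_h$ and, for Laurent polynomials $X$ \cite[Ch.~6 and 8]{FBZ},
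\begin{equation}\label{R}
\pl_tR(f_t)=R(f_t)L\Big(\frac{\dot f_t}{zf_t'}\Big),\qquad R(f)^{-1}L(X)R(f)\in L(X^f)+\C .
\end{equation}

\noindent\textbf{Diffeomorphisms.} By \cite{GW,TL}, there is a strongly continuous projective unitary representation $U$ of ${\rm Diff}_+(\T)$ on $\mc V$ that preserves $\mc V^\infty$. Along a smooth path the phases can be chosen so that, on $\mc V^\infty$,
\begin{equation}\label{U}
\pl_tU(\psi_t)=iU(\psi_t)L(\dot\psi_t/\psi_t'),\qquad U(\psi)^{-1}L(X)U(\psi)\in L(X^\psi)+\C .
\end{equation}
The constant in the second relation is the usual Schwarzian term; see \cite{FH}. For $X=1$ and $\rho=1/\psi'$, an integration by parts puts it in the form
\begin{equation}\label{schw}
U(\psi)^{-1}L_0U(\psi)=L(\rho)+\frac{\cc}{24}\kappa(\rho),\qquad\kappa(\rho)=1+\int_\T\Big(\frac{\rho'^2}{\rho}-\rho\Big).
\end{equation}

\subsection{Liouville amplitudes}\label{secL}
We identify a field on $\T$ with its harmonic extension
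\[u(z)=c+{\rm Re}\sum_{n\ge1}\frac{x_n+iy_n}{\sqrt n}z^n .\]
The measure $\mu_0=dc\otimes\P_\T$ then lives on the Polish space ${\rm Harm}$ of real harmonic functions on $\D$. Under $\P_\T$ the $x_n,y_n$ are independent standard Gaussians. We use the following results.

\smallskip\noindent\textbf{(L1) Spectral decomposition} \cite{GKRV1}, \cite[Theorem 1.2]{BGKRV}; see also \cite[Section 1]{BGKRX}. Let $\mc V_p$ be the completed module with $\cc=c_{\rm L}$ and $h=(Q^2+p^2)/4$, and let $\overline{\mc V}_p$ be its conjugate space. There is a unitary identification
\[\mc H=\int^\oplus_{\R_+}\mc V_p\otimes\overline{\mc V}_p\,dp\]
in which $\bH=L_0\otimes1+1\otimes\bar L_0$. On $\Hf$ one has $\bL_n=L_n\otimes1$ and $\tilde\bL_n=1\otimes\bar L_n$. The last statement is proved in \cite{BGKRV} for the generalised eigenstates, which are continuous in $p$ with values in a weighted version of $\mc D(\mc Q)$. It passes to $\Hf$ by integrating in $p$ and testing against functions with compact support in $c$.

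\smallskip\noindent\textbf{(L2) Analytic propagators} \cite[Theorem 1.1]{BGKR}. One has $\bT_{rz}=r^\bH$. Let $(f_t)$ be a smooth path of thick elements of $\mc U$, all univalent on a fixed neighbourhood of $\overline\D$. Then $\bT_{f_t}$ is bounded on $\mc H$ and differentiable in $\mc L(\mc D(\mc Q))$, with $\pl_t\bT_{f_t}=-\bT_{f_t}\bH_{\dot f_t/f_t'}$.

\smallskip\noindent\textbf{(L3) Analytic amplitudes} \cite[Sections 4 and 5]{GKRV2}, \cite[Proposition 3.1, Corollary 3.5, Lemma 4.20]{BGKR}. The amplitude of a surface with analytic boundary parametrisations is a non-negative, non-zero function of the boundary fields. It does not depend on the orientation, and a change of admissible metric multiplies it by a positive constant. It lies in $\mc H^{\otimes b}$ under the Seiberg bounds, and it is the kernel of a bounded operator for a thick analytic annulus. Up to positive constants, gluing corresponds to composition. For thick analytic $f,g\in\mc U$, the amplitudes of $(\id,f)$ and $(g,f)$ are proportional to $\bT_f$ and $\bT_g^*\bT_f$.

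\section{Annulus propagators}

\subsection{Annuli in a highest weight module}\label{sec31}
For an annulus $\ff=(g,f)$, define a sesquilinear form on $V$ by
\[B_\ff(\xi,\xi')=\langle R(f)\xi,R(g)\xi'\rangle .\]
When this form is bounded we identify it with an operator on $\mc V$.

\begin{proposition}\label{chiral}
For every annulus, $\|B_\ff\|=\exp\big(-h\,\tau(\ff)+\frac{\cc}{24}I(\ff)\big)$.
\end{proposition}

We first prove two lemmas on analytic curves. Let $k$ be univalent near $\{e^{-t_1}\le|z|\le e^{-t_0}\}$, and suppose that the curves $\mc C_t=k(e^{-t}\T)$ wind once positively around $0$. Let $A$ be the region they sweep out. Let $f_t$ map $\D$ conformally onto the inside of $\mc C_t$, with $f_t(0)=0$ and $f_t'(0)>0$. It is smooth in $(t,z)\in[t_0,t_1]\times\overline\D$. Put $\ell=\log k^{-1}$, and define circle diffeomorphisms $\psi_t$ and numbers $a_t$ by
\begin{equation}\label{psi}
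\ell(f_t(e^{i\theta}))=-t+i\psi_t(\theta),\qquad a_t=E_{f_t(\D)}(\vartheta_{f_t}).
\end{equation}

\begin{lemma}\label{chain}
The function $\vartheta$ on $A$ that equals $\vartheta_{f_t}$ on each $\mc C_t$ is a continuous branch of $\arg(w\ell'(w))$, and hence is harmonic. On $V$,
\[U(\psi_{t_0})R(f_{t_0}^{-1}\circ f_{t_1})=\lambda\,e^{-(t_1-t_0)L_0}U(\psi_{t_1}),\]
where $\lambda\in\C$ satisfies
\[\frac{24}{\cc}\log|\lambda|=t_1-t_0+\log\frac{f_{t_1}'(0)}{f_{t_0}'(0)}+E_A(\vartheta)+a_{t_1}-a_{t_0}.\]
\end{lemma}

\begin{proof}
Let $Y=-\dot f_t/(zf_t')$, which is holomorphic in $\D$, and write $Y=\rho+i\sigma$ on $\T$. Differentiating \eqref{psi} in $\theta$ and in $t$ gives
\[\ell'(f_t)\,zf_t'=\psi_t',\qquad \rho=1/\psi_t',\qquad\sigma=-\dot\psi_t/\psi_t' .\]
The first identity says that $w\ell'(w)=\psi_t'\,e^{-\Lambda_{f_t}(z)}$ at $w=f_t(z)$. This proves the claim on $\vartheta$.

\textbf{Step 1: the operator identity.} For $\xi\in V$ let $Z_t=U(\psi_t)R(f_t)^{-1}\xi$. The vector $R(f_t)^{-1}\xi$ stays in a finite dimensional subspace of $V$. By \eqref{R}, \eqref{U} and \eqref{schw},
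\[\dot Z_t=U(\psi_t)\big(L(Y)-iL(\sigma)\big)R(f_t)^{-1}\xi=U(\psi_t)L(\rho)R(f_t)^{-1}\xi=\Big(L_0-\frac{\cc}{24}\kappa(\rho)\Big)Z_t .\]
Hence $\exp\big(\frac{\cc}{24}\int_{t_0}^t\kappa(\rho)\,ds\big)\,e^{-(t-t_0)L_0}Z_t$ is constant. This is the stated identity, with $\frac{24}\cc\log|\lambda|=\int_{t_0}^{t_1}\kappa(\rho)\,dt$. Since $\pl_t\log f_t'(0)=-Y(0)=-\int_\T\rho$, it remains to prove
\begin{equation}\label{dual}
\int_{t_0}^{t_1}\int_\T\frac{\rho'^2}\rho\,dt=E_A(\vartheta)+a_{t_1}-a_{t_0}.
\end{equation}

\textbf{Step 2: the energy identity.} Write $\Lambda=\Lambda_{f_t}$, and $z\Lambda'=\alpha+i\beta$ on $\T$. From $\pl_t\log f_t=-Ye^\Lambda$ and $e^\Lambda=z\pl_z\log f_t$ we get $\dot\Lambda=-zY'-Yz\Lambda'$. On $\T$ one has $zY'=\sigma'-i\rho'$. The holomorphic function $z\Lambda'\cdot zY'$ vanishes at $0$, so $\int_\T\alpha\sigma'=-\int_\T\beta\rho'$. As $a_t=\frac1{2\pi}\int_\D|\Lambda'|^2$, we obtain
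\[\dot a_t={\rm Re}\int_\T\overline{z\Lambda'}\,\dot\Lambda=\int_\T\big(2\beta\rho'-\rho(\alpha^2+\beta^2)\big).\]
Next, differentiate $\vartheta(f_t(e^{i\theta}))=-{\rm Im}\,\Lambda(e^{i\theta})$ in $\theta$ and in $t$. With $q=\vartheta\circ f_t$ this gives, on $\T$,
\[\pl_\theta q=-\alpha,\qquad-\rho\,\pl_rq-\sigma\,\pl_\theta q=-\rho'+\rho\beta+\sigma\alpha .\]
So $\pl_rq=\rho'/\rho-\beta$. The Jacobian of $(t,\theta)\mapsto f_t(e^{i\theta})$ is $\rho|f_t'|^2$ in absolute value. Therefore
\[E_A(\vartheta)=\int_{t_0}^{t_1}\int_\T\rho\Big(\alpha^2+\Big(\frac{\rho'}\rho-\beta\Big)^2\Big)dt=\int_{t_0}^{t_1}\Big(\int_\T\frac{\rho'^2}\rho-\dot a_t\Big)dt,\]
which is \eqref{dual}.
\end{proof}

\begin{lemma}\label{curve}
Let $\ff=(g,f)$ be an analytic welding pair of $\psi$. Then $\vartheta_f=-\vartheta_g\circ\iota$ on $f(\T)$, and $B_\ff=\lambda\,U(\psi)$ with $|\lambda|=e^{\cc I(\ff)/24}$.
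\end{lemma}

\begin{proof}
Consider the non-zero form $C(\xi,\xi')=\langle U(\psi)R(f)^{-1}\xi,R(g)^{-1}\xi'\rangle$ on $V$. Take $X=z^n$ and $X^\dagger=z^{-n}$. On $\T$ we have $X^f=(X^{g^*})^\psi$ and $\overline{X^{g^*}}=(X^\dagger)^g$. So \eqref{R} and \eqref{U} give constants $d_n$ with
\[C(L_n\xi,\xi')=C(\xi,L_{-n}\xi')+d_nC(\xi,\xi').\]
Applying this twice gives $C([L_n,L_m]\xi,\xi')=C(\xi,[L_{-m},L_{-n}]\xi')$. Hence $(n-m)d_{n+m}=0$ for all $n,m$, and all $d_n$ vanish. Thus $C$ is a contravariant form, and so a multiple of the scalar product. This means that $B_\ff=\lambda U(\psi)$ for some $\lambda\neq0$. In particular
\begin{equation}\label{hw}
|f'(0)g'(0)|^h=|\lambda|\,|\langle U(\psi)e_h,e_h\rangle| .
\end{equation}

After a rotation we may assume that $f'(0)>0$. Apply Lemma \ref{chain} with $k=g^*$ on $[-T,0]$, so that $f_0=f$ and $\psi_0=\psi$, and call the constant $\lambda_T$. The matrix element at $(e_h,e_h)$ gives
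\[\Big(\frac{e^Tf'(0)}{f_{-T}'(0)}\Big)^h|\langle U(\psi_{-T})e_h,e_h\rangle|=|\lambda_T|\,|\langle U(\psi)e_h,e_h\rangle| .\]
As $T\to\infty$, we have $e^{-T}f_{-T}\to z/|g'(0)|$ in $C^\infty(\overline\D)$, and $\psi_{-T}$ tends smoothly to a rotation. Comparing with \eqref{hw} gives $|\lambda|=\lim|\lambda_T|$. Moreover $a_{-T}\to0$, and the function $\vartheta$ of Lemma \ref{chain} tends to $0$ at infinity. So $\vartheta$ is the branch $-\vartheta_g\circ\iota$ of $\arg(w\ell'(w))$, which proves the first claim. Finally, since $\tau(\ff)=0$,
\[\frac{24}{\cc}\log|\lambda|=\log|f'(0)g'(0)|+E_{\iota g(\D)}(\vartheta_g\circ\iota)+E_{f(\D)}(\vartheta_f)=I(\ff).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{chiral}]
Suppose first that $\ff$ is thick and analytic, with $f'(0)>0$. Let $k$ map $\{e^{-\tau}<|z|<1\}$ conformally onto the region $A$ between the two disks, with $k(\T)=g^*(\T)$. It extends across both circles, so Lemma \ref{chain} applies on $[0,\tau]$, with $f_\tau=f$. The pair $(g,f_0)$ is an analytic welding pair, and $B_\ff=B_{(g,f_0)}R(f_0^{-1}\circ f)$. By the two lemmas, $B_\ff=\lambda\,U_1e^{-\tau L_0}U_2$ with $U_1,U_2$ unitary and
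\[\frac{24}\cc\log|\lambda|=\tau+\log|f'(0)g'(0)|+E_{\iota g(\D)}(\vartheta_g\circ\iota)+E_A(\vartheta)+E_{f(\D)}(\vartheta_f).\]
The function $\vartheta$ is harmonic in $A$ and matches the prescribed values on both boundary curves. By Dirichlet's principle the last three terms add up to $\mc E(\ff)$. Since $\|e^{-\tau L_0}\|=e^{-h\tau}$, the formula follows.

For general $\ff$ we have $B_{\ff^r}=r^{L_0}B_\ff r^{L_0}$. Hence $\|B_{\ff^r}\|$ increases to $\|B_\ff\|$ as $r\uparrow1$. The winding function of $f(r\,\cdot)$ is the restriction of $\vartheta_f$ to $f(r\D)$. So the constraints in \eqref{energy} for $\ff^r$ increase to those for $\ff$. Admissible functions of bounded energy are bounded in $H^1(\hat\C)$ by Poincar\'e's inequality. Weak compactness then gives $\mc E(\ff^r)\uparrow\mc E(\ff)$, and in the same way $\tau(\ff^r)\downarrow\tau(\ff)$. Let $r\uparrow1$ in the formula for $\ff^r$.
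\end{proof}

\subsection{Quantisation of univalent maps}
Let $R_p$ and $B^p_\ff$ denote $R$ and $B_\ff$ for the module $\mc V_p$. Using (L1), define for $F,G\in\Hf$
\begin{equation}\label{defTT}
\bR(f)=\int^\oplus R_p(f)\otimes\overline{R_p(f)}\,dp,\qquad\bT_\ff(F,G)=\langle\bR(f)F,\bR(g)G\rangle .
\end{equation}
On each space $1_{[0,N]}(\bH)\mc H$, the operator $\bR(f)$ is bounded, invertible and norm continuous in a finite jet of $f$. It does not depend on the choice of $\log f'(0)$. The form $\bT_\ff$ is unchanged when the annulus is dilated, and $\bT_{\ff^r}=r^\bH\bT_\ff r^\bH$.

If $\mc E(\ff)<\infty$, then $\bT_\ff=\int^\oplus B^p_\ff\otimes\overline{B^p_\ff}\,dp$ has norm ${\rm ess\,sup}_p\|B_\ff^p\|^2$. By Proposition \ref{chiral},
\begin{equation}\label{normTT}
\|\bT_\ff\|=\exp\Big(-\frac{Q^2}2\tau(\ff)+\frac{c_{\rm L}}{12}I(\ff)\Big).
\end{equation}
This also holds when $\mc E(\ff)=\infty$, because $\|\bT_\ff\|\ge\|\bT_{\ff^r}\|\to\infty$.

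We now relate this form to the probabilistic propagator. Let $X_\D$ be the Dirichlet Gaussian free field (GFF) on $\D$, with covariance $\log\frac{|1-z\bar w|}{|z-w|}$, and let $M_\gamma$ be the Gaussian multiplicative chaos measure. For $f\in\mc U$, the Markov property gives $X_\D=X_f+\mathfrak h_f$. Here $X_f$ is a Dirichlet GFF in $f(\D)$, and $\mathfrak h_f$ is independent of it and harmonic in $f(\D)$.

\begin{definition}\label{defT}
For $f\in\mc U$, $u\in{\rm Harm}$ and a Borel function $F\ge0$ on ${\rm Harm}$, set
\[u_f=(u+\mathfrak h_f)\circ f+Q\,{\rm Re}\,\Lambda_f,\qquad\mc M_f=\int_{\D\setminus f(\D)}|x|^{-\gamma Q}M_\gamma(u+X_\D,dx),\]
\[\bT_fF(u)=|f'(0)|^{Q^2/2}\,\E\big[F(u_f)e^{-\mu\mc M_f}\big].\]
Let $\|\bT_f\|\in[0,\infty]$ be the supremum of $\|\bT_fF\|_{L^2(\mu_0)}$ over such $F$ with $\|F\|_{L^2(\mu_0)}\le1$.
\end{definition}

For thick smooth $f$, the function $u_f$ is the harmonic extension of $((u+X_\D)\circ f+Q\log|f'/f|)|_\T$. So this is the operator of \cite{BGKRV,BGKR}. When $\|\bT_f\|<\infty$, the kernel $\bT_f$ induces a bounded operator on $\mc H$ with that norm.

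Under $\P_\T\otimes\P$, the field $u-c+X_\D$ has covariance $-\log|z-w|$, and its chaos measure has finite expected mass on $\D$. Hence $\mc M_f<\infty$ almost surely for $\mu_0$-almost every $u$, and $\bT_f1>0$ almost everywhere.

\begin{lemma}\label{comp}
For $f,k\in\mc U$, one has $\bT_{f\circ k}=\bT_f\circ\bT_k$ as kernels.
\end{lemma}

\begin{proof}
We adapt \cite[Proposition 3.3]{BGKR}. The mass $\mc M_f$ depends only on the field outside $\overline{f(r\D)}$. So $(\mc M_f,\mathfrak h_f)$ is independent of $X_{f_r}$ for every $r<1$, and hence of the limit $X_f$. Thus $X'=X_f\circ f$ is a Dirichlet GFF on $\D$ that is independent of $(\mc M_f,u_f)$.

Use primes for objects built from $X'$ and the initial state $u_f$. We have $\mathfrak h_{f\circ k}\circ f=\mathfrak h_f\circ f+\mathfrak h'_k$ on $k(\D)$, and $\Lambda_{f\circ k}=\Lambda_f\circ k+\Lambda_k$. Therefore $u_{f\circ k}=(u_f)'_k$. By the coordinate change rule for $M_\gamma$ \cite[Theorem 2.8]{BP}, the part of $\mc M_{f\circ k}$ coming from $f(\D\setminus k(\D))$ is
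\[\int_{\D\setminus k(\D)}|f(y)|^{-\gamma Q}M_\gamma\big((u+X_\D)\circ f+Q\log|f'|,dy\big)=\int_{\D\setminus k(\D)}|y|^{-\gamma Q}M_\gamma(u_f+X',dy).\]
So $\mc M_{f\circ k}=\mc M_f+\mc M_k'$. Now condition on $(\mc M_f,u_f)$.
\end{proof}

\begin{proposition}\label{ident}
For $f\in\mc U$ one has $\|\bT_f\|=\|\bT_{(\id,f)}\|$. When this norm is finite, $\bT_f=\bR(f)$ on $\Hf$.
\end{proposition}

\begin{proof}
Let $f$ be thick and analytic. By Schwarz's lemma, the path $t\mapsto f(tz)/t$, followed by a rotation, joins $f$ to $|f'(0)|z$ within the class of (L2). Call this path $f^t$. By \eqref{R} and (L1),
\[\pl_t\bR(f^t)=-\bR(f^t)\bH_{\dot f^t/(f^t)'}\quad\text{on }\Hf .\]
So by (L2), $\bT_{f^t}\bR(f^t)^{-1}F$ is constant in $t$ for each $F\in\Hf$. It equals $F$ at the dilation. Hence $\bT_f=\bR(f)$.

For general $f$, Lemma \ref{comp} gives $\bT_{f_r}=\bT_fr^\bH$, and so $\|\bT_{f_r}\|\le\|\bT_f\|$. Conversely, let $r\uparrow1$. Then $u_{f_r}\to u_f$ in probability, and $\mc M_{f_r}\downarrow\mc M_f$ for $\mu_0$-almost every $u$. By Fatou's lemma,
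\[\|\bT_fF\|\le\liminf_{r\to1}\|\bT_{f_r}\|\,\|F\|\]
for bounded continuous $F\ge0$. This extends to lower semicontinuous $F$ by monotone convergence, and then to Borel $F$ by outer regularity of $\mu_0$. Hence $\|\bT_f\|=\lim\|\bR(f)r^\bH\|=\|\bT_{(\id,f)}\|$. If this is finite, the identity $\bT_fr^\bH=\bR(f)r^\bH$ gives the last claim.
\end{proof}

\begin{lemma}\label{FH}
If $f\in\mc U$ is not WP, there is a Borel set $N$ with $\mu_0(N)=0$ and $\bT_f1_{N^c}=0$ almost everywhere. In particular $\|\bT_f\|=\infty$.
\end{lemma}

\begin{proof}
Under $\P_\T\otimes\P$, the field $u_f-c$ is Gaussian with covariance
\[-\log|f(z)-f(w)|-\log\frac{|1-z\bar w|}{|z-w|}=-\log|1-z\bar w|+{\rm Re}\sum_{m,n\ge0}b_{mn}z^mw^n .\]
So its coordinates $((x_n),(y_n))$ have covariance
\[1+\Gamma,\qquad\Gamma=\begin{pmatrix}{\rm Re}\,G_f&{\rm Im}\,G_f\\{\rm Im}\,G_f&-{\rm Re}\,G_f\end{pmatrix}.\]
By the Feldman--H\'ajek theorem \cite{Bo}, their law is singular with respect to $\P_\T$ unless $\Gamma$ is Hilbert--Schmidt and $1+\Gamma$ is positive and invertible. The operator $\Gamma$ anticommutes with $(x,y)\mapsto(-y,x)$, so its spectrum is symmetric. Also $\|\Gamma\|=\|G_f\|$. The two conditions would thus make $G_f$ Hilbert--Schmidt with norm less than $1$, which (W1) excludes.

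Let $N$ be the product of $\R$ with a $\P_\T$-null set that carries the law of these coordinates. Then $\bT_f1_N=\bT_f1>0$ almost everywhere, although $\|1_N\|=0$.
\end{proof}

\begin{corollary}\label{nec}
If $\mc E(g,f)<\infty$, then $f$ and $g$ are WP.
\end{corollary}

\begin{proof}
The map $f$ is bounded, since it omits $\iota g(\D)$. Choose $\delta>0$ with $\delta\overline{f(\D)}\subset\D$. Dilating an admissible function in \eqref{energy} and cutting it off shows that $\mc E(\id,\delta f)<\infty$. By \eqref{normTT}, Proposition \ref{ident} and Lemma \ref{FH}, $f$ is WP. The same applies to $g$, because $\mc E(g,f)=\mc E(f,g)$.
\end{proof}

\begin{remark}\label{example}\rm
Fix $\alpha\in(1/2,1)$ and a smooth non-zero function $\chi\ge0$ supported in $(0,1)$. Take disjoint arcs $[\theta_n,\theta_n+l_n]$ with $l_n=\delta n^{-1/\alpha}$. The function $s(\theta)=\sum_nl_n^{1+\alpha}\chi((\theta-\theta_n)/l_n)$ is $C^{1,\alpha}$. Let $f\in\mc U$ map onto $\{|z|<e^{-s(\arg z)}\}$. By Kellogg's theorem $\log f'\in C^\alpha(\overline\D)$, so $f$ is WP. On $f(\T)$ one has $|\vartheta_f|=|\arctan s'|$. Cauchy--Schwarz along the radial segments from $f(\T)$ to $\T$ gives
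\[2\pi\mc E(f)\ge\int_{s>0}\frac{\arctan^2s'}{s}\,d\theta\ge C\sum_nl_n^\alpha=\infty .\]
So $\bT_f$ is unbounded.
\end{remark}

\section{Analyticity of propagators}

\subsection{Thick Weil--Petersson annuli}

\begin{proposition}\label{thick}
The thick annuli with WP maps form an open set in the chart $(\log g',\log f')\in\Dir^2$, and $I$ is locally bounded above on it. On this set, $B_\ff\in\mc L(\mc V)$ and $\bT_\ff\in\mc L(\mc H)$ are real-analytic functions of $\ff$.
\end{proposition}

\begin{proof}
\textbf{Step 1: openness.} For $\phi\in\Dir$ put $f^\phi(z)=\int_0^ze^\phi$. By Cauchy--Schwarz,
\[|\phi(z)|^2\le\|\phi\|^2\Big(1+\log\frac1{1-|z|^2}\Big),\qquad(1-|z|^2)|\phi'(z)|\le\|\phi\| .\]
The first bound shows that $\phi\mapsto f^\phi\in C(\overline\D)$ is continuous. So the disjointness of the two closed disks is an open condition.

Suppose that $f_0=f^{\phi_0}$ is WP. By Martio and Sarvas \cite{MS}, a locally injective holomorphic map $\Phi$ on a bounded quasidisk is injective as soon as $|\Phi''/\Phi'|$ is at most a small multiple of the hyperbolic density. Apply this to $\Phi=f^\phi\circ f_0^{-1}$, using the second bound. We find $\delta>0$ such that $f^\phi$ is univalent for $\|\phi-\phi_0\|<2\delta$. If $\|\phi-\phi_0\|<\delta$, the maps $f^{\phi_0+\lambda(\phi-\phi_0)}\circ f_0^{-1}$, for $|\lambda|<2$, form a holomorphic motion. By S{\l}odkowski's theorem \cite{Sl}, $f^\phi$ has a $K$-quasiconformal extension $F$ to $\hat\C$, with $K$ independent of $\phi$. In particular $f^\phi$ is WP.

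\textbf{Step 2: the energy bound.} We have $\Lambda_f'=\phi'-(f'/f-1/z)$. By Koebe's distortion theorem, the bracket is bounded on $|z|\le\frac12$, and $|f|\geq\frac29|f'(0)|$ on $|z|\ge\frac12$. Also $\int_\D|f'|^2\le\pi\sup|f|^2$. Hence
\begin{equation}\label{Lam}
\int_\D|\Lambda_f'|^2\ \text{ is locally bounded as a function of }\log f'\in\Dir .
\end{equation}
Extend $-{\rm Im}\,\Lambda_f$ to $\hat\C$ by reflection in $\T$, and compose with $F^{-1}$. This gives an extension $\tilde\vartheta_f$ of $\vartheta_f$ with locally bounded energy. It has mean zero on the disk $|w|<|f'(0)|/4$, so it is locally bounded in $H^1(\hat\C)$. Do the same for $g$.

Fix a smooth function $\chi$ equal to $1$ near the inner closed disk of the base annulus, and to $0$ near the outer one. Then $\chi\tilde\vartheta_f-(1-\chi)\tilde\vartheta_g\circ\iota$ is admissible in \eqref{energy} for all nearby annuli. So $\mc E$ is locally bounded. Finally, Koebe's one-quarter theorem gives $e^\tau|f'(0)g'(0)|\le16$, and hence $I\le\mc E+\log16$.

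\textbf{Step 3: analyticity.} A locally bounded operator-valued map on an open subset of a complex Banach space is holomorphic in norm as soon as its matrix elements on a dense subspace are holomorphic. The matrix elements of $B_\ff$ on $V$ are holomorphic in $\log f'$ and antiholomorphic in $\log g'$. By Proposition \ref{chiral} and Step 2, the same then holds for $B_\ff$ in norm.

For two annuli $\ff,\tilde\ff$ in our open set, put
\[\bT(\ff,\tilde\ff)=\int^\oplus B^p_\ff\otimes\overline{B^p_{\tilde\ff}}\,dp,\qquad\text{so that}\quad\|\bT(\ff,\tilde\ff)\|\le e^{\frac{c_{\rm L}}{24}(I(\ff)+I(\tilde\ff))}.\]
Its matrix elements on $\Hf$ are holomorphic in $(\log f',\log\tilde g')$ and antiholomorphic in $(\log g',\log\tilde f')$. The same therefore holds in norm. So $\bT_\ff=\bT(\ff,\ff)$ is real-analytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Part 1) follows from Lemma \ref{comp}, Proposition \ref{ident} and \eqref{normTT}. Part 2) follows from Lemma \ref{FH} and Proposition \ref{thick}. The latter also gives 3) for $m=0$.

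Near a point of $\mc S_\WP$ there is $t>0$ such that $e^tf\in\mc S_\WP$. Then $\bT_f=e^{-t\bH}\bT_{e^tf}$, and $e^{-t\bH}$ maps $\mc H$ continuously to $\mc D(\bH^m)$. This gives 3) for all $m$. The derivative is computed on $\Hf$ from $\bT_f=\bR(f)$ and \eqref{R}.
\end{proof}

\subsection{Thin annuli and gluing}

\begin{corollary}\label{group}
For $\psi\in\WP(\T)$ with welding pair $\ff$, the form $B_\ff$ is a non-zero multiple of a unitary operator. The operators $B_\ff/\|B_\ff\|$ extend $U$ from the analytic diffeomorphisms to a strongly continuous projective unitary representation of $\WP(\T)$.
\end{corollary}

\begin{proof}
For analytic $\psi$, Lemma \ref{curve} and \eqref{Lam} bound $\|B_\ff\|$ locally uniformly in the topology of $\WP(\T)$. The matrix elements on $V$ are continuous, so by (W2) the norm $\|B_\ff\|$ is locally bounded on all of $\WP(\T)$.

Let $\psi_n\to\psi$, with welding pairs $\ff_n\to\ff$. The annuli $(g,f_r)$ and $(g_r,f)$ are thick. So Proposition \ref{thick} gives $B_{\ff_n}r^{L_0}\to B_\ff r^{L_0}$ and $r^{L_0}B_{\ff_n}\to r^{L_0}B_\ff$ in norm. As $r^{L_0}$ has dense range, both $B_{\ff_n}\to B_\ff$ and $B_{\ff_n}^*\to B_\ff^*$ strongly.

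Taking the $\psi_n$ analytic shows that $B_\ff$ is a multiple of a unitary. It is non-zero because $B_\ff(e_h,e_h)\neq0$. Taking the $\psi_n$ arbitrary gives strong continuity. The group law holds on a dense subgroup of a topological group, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
1) The norm is given by \eqref{normTT}. Let $\ff$ be thick and analytic, with amplitude $\mc A$. For small $r$, both maps of $\ff^r$ are thick elements of $\mc U$. By (L3) and Proposition \ref{ident},
\[r^\bH\mc A\,r^\bH\propto\bT_{g_r}^*\bT_{f_r}=r^\bH\bT_\ff r^\bH .\]
Since $r^\bH$ is a bijection of $\Hf$, we get $\mc A\propto\bT_\ff$.

3) This follows from Corollary \ref{nec} and Proposition \ref{thick}.

4) The criterion follows from Corollaries \ref{nec} and \ref{group}. For a welding pair $\tau=0$, so $\|B^p_\ff\|$ does not depend on $p$. Hence $\bT_\ff/\|\bT_\ff\|$ is unitary, and it is strongly continuous by dominated convergence in $p$. The phases cancel in $B^p_\ff\otimes\overline{B^p_\ff}$. The group law follows from 2), because a positive constant relating two unitaries equals $1$.

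2) Let $\ff_1,\ff_2$ have finite energy. Their maps are WP by Corollary \ref{nec}, so $\ff_1\#\ff_2$ is defined. We first show that $\ff_1^r\#\ff_2^r\to\ff_1\#\ff_2$ locally uniformly as $r\uparrow1$, after suitable dilations.

Let $F_1$ be a quasiconformal extension of $f_1$. Let $\delta_r(z)=rz|z|$ for $1\le|z|\le1/r$, and $\delta_r(z)=z$ for $|z|\geq1/r$. Then $F_1\circ\delta_r\circ F_1^{-1}$ maps $\hat\C\setminus f_1(\D)$ onto $\hat\C\setminus f_1(r\D)$. It sends $f_1(z)$ to $f_1(rz)$ for $z\in\T$, and it is the identity outside a collar that shrinks to $f_1(\T)$. Define the symmetric map on the second piece. Together these give a homeomorphism $\Phi_r$ between the two welded spheres, which is quasiconformal uniformly in $r$.

Let $\Psi$ and $\Psi_r$ be the uniformising maps, scaled so that $\Psi_r\circ\Phi_r\circ\Psi^{-1}$ fixes $0,1,\infty$. Every limit of these maps is quasiconformal, and is conformal off a quasicircle. So it is the identity. On compact subsets of $f_2(\D)$ and of $\iota g_1(\D)$, the map $\Phi_r$ is the identity for $r$ near $1$. The convergence follows.

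By 1) and (L3), there are $\lambda_r>0$ with
\[r^\bH\bT_{\ff_1}r^{2\bH}\bT_{\ff_2}r^\bH=\lambda_r\bT_{\ff_1^r\#\ff_2^r}.\]
The left side tends strongly to $\bT_{\ff_1}\bT_{\ff_2}$. The forms $\bT_{\ff_1^r\#\ff_2^r}$ tend pointwise on $\Hf$ to the non-zero form $\bT_{\ff_1\#\ff_2}$. Hence $\bT_{\ff_1}\bT_{\ff_2}=\lambda\bT_{\ff_1\#\ff_2}$ for some $\lambda\ge0$.

To see that $\lambda>0$, complete $g_2$ to a welding pair $(g_2,f_0)$, which is WP by (W2). On $\Hf$ we have $\bT_{\ff_2}=\bT_{(g_2,f_0)}\bR(f_0^{-1}\circ f_2)$. The first factor is a multiple of a unitary and the second is a bijection of $\Hf$. So $\bT_{\ff_2}$ has dense range, and $\bT_{\ff_1}\bT_{\ff_2}\ne0$. Thus $\lambda>0$ and $\bT_{\ff_1\#\ff_2}$ is bounded. By 1), $\ff_1\#\ff_2$ has finite energy.
\end{proof}

\subsection{Analyticity of surface amplitudes}
Let $S$ be a rigged surface. Each closed disk $\zeta_j(\overline\D)$ has arbitrarily small neighbourhoods bounded by analytic Jordan curves. So we can write $\zeta_j=\zeta_j^0\circ k_j$, where the $\zeta_j^0$ define an analytically rigged surface $S^0$ and the $k_j\in\mc U$ are thick. We call $\zeta_j$ WP if $k_j$ is.

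\begin{definition}\label{defA}
The amplitude of $S$ is the measure on ${\rm Harm}^b$ given by
\[\mc A_S(F)=\int\mc A_{S^0}\cdot\big(\bT_{k_1}\otimes\dots\otimes\bT_{k_b}\big)F\ d\mu_0^{\otimes b},\qquad F\geq0 .\]
\end{definition}

Any two choices of $S^0$ contain the disks of a common third choice. So by (L3) and Lemma \ref{comp}, $\mc A_S$ is independent of all choices up to a positive constant. By (L3) it is Segal's amplitude when the $\zeta_j$ are analytic.

\begin{proof}[Proof of Theorem \ref{th3}]
1) The measure $\mc A_S$ is non-zero, since $\mc A_{S^0}\ge0$ is non-zero and $\bT_{k_j}1>0$ almost everywhere. If all the $k_j$ are WP, it has the density $(\bigotimes_j\bT_{k_j}^*)\mc A_{S^0}\in\mc H^{\otimes b}$ by Theorem \ref{th1}. If some $k_j$ is not WP, then by Lemma \ref{FH} it is carried by the null set $\{u_j\in N\}$.

2) Fix $1<r_1<r_2<r_3<1+\varepsilon$ so close to $1$ that the maps $\zeta_j(r_3\,\cdot)$ define an analytically rigged surface $S^0$. Then $S\cdot\bs\eta$ is obtained by gluing to $S^0$ the regions between $r_3\T$ and $\eta_j(\T)$. We write such a region as an annulus $\mathbf a(\eta_j)$.

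Let $\chi$ be smooth, equal to $1$ on $[1,r_1]$ and to $0$ on $[r_2,\infty)$. For $\eta$ near the identity, $F(z)=z+\chi(|z|)(\eta(z)-z)$ is a diffeomorphism from $\{|z|\ge1\}$ onto the closed exterior of $\eta(\T)$. Its Beltrami coefficient, extended by $0$ to $\D$, is supported in $\{r_1\le|z|\le r_2\}$ and is holomorphic in $\eta$. Let $\Theta$ be the quasiconformal map with this coefficient that fixes $0,1,\infty$. It depends holomorphically on $\eta$ by \cite{AB}. The conformal map $\Theta\circ F^{-1}$ identifies our region with the annulus $\mathbf a(\eta)=(g,f)$ given by $f=\Theta|_\D$ and $g^*(z)=\Theta(r_3z)$.

Both $f$ and $g$ are univalent on a fixed disk larger than $\D$. So $\log f'\in\Dir$ is holomorphic in $\eta$ and $\log g'\in\Dir$ is antiholomorphic in $\eta$. By (L3) and Theorem \ref{th2},
\[\mc A_{S\cdot\bs\eta}\propto\mc A_{S^0}\circ\bigotimes_j\bT_{\mathbf a(\eta_j)},\qquad\mc A_{S\cdot\bs\eta\cdot\mathbf k}\propto\mc A_{S^0}\circ\bigotimes_j\bT_{\mathbf a(\eta_j)}\bT_{k_j}.\]
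The right-hand sides are non-zero real functions. They are real-analytic in $\mc H^{\otimes b}$ by Proposition \ref{thick}, and so are their normalisations.

For any such family $\mc B$, the derivative of $\mc B/\|\mc B\|$ is $\Pi\,D\mc B/\|\mc B\|$. So \eqref{ward} at $S\cdot\mathbf k$ follows from Theorem \ref{th1}. At $S\cdot\bs\eta$ we apply \cite[Theorem 1.2]{BGKR} to the surface $S\cdot\bs\eta$ and the deformations $\eta_j^{-1}\circ(\eta_j+tv_j)$. That theorem states that, as a functional on $\mc D(\mc Q)^{\otimes b}$, the derivative of the amplitude $\mc A$ is $-\sum_j\mc A\circ\bH^{(j)}_{v_j/\eta_j'}$ plus a real multiple of $\mc A$. Since $\hat{\mc A}$ is differentiable in norm, this functional is bounded and \eqref{ward} holds. Varying one $j$ at a time shows that each term is bounded.

3) Write $S_1,S_2$ in terms of analytically rigged surfaces $S_1^0,S_2^0$. Then $\mc A_{S_1}\circ\mc A_{S_2}$ is obtained from $\mc A_{S_1^0}$ and $\mc A_{S_2^0}$ by inserting an operator $\bT_k\bT_{k'}^*$ at each glued pair of circles, with $k,k'\in\mc S_\WP$. The free circles keep the operators of Definition \ref{defA}. By Theorem \ref{th2},
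\[\bT_k\bT_{k'}^*=\bT_{(\id,k)}\bT_{(k',\id)}\propto\bT_{(\id,k)\#(k',\id)} .\]
The annulus $(\id,k)\#(k',\id)$ is thick and analytic, because the rough seam lies in its interior. So the right side is proportional to its Segal amplitude. This annulus is exactly the part of $S_1\#S_2$ that lies between the corresponding circles of $S_1^0$ and $S_2^0$. The claim now follows from the analytic gluing in (L3).
\end{proof}

\begin{thebibliography}{BGKRX}

\bibitem[AB]{AB} L. Ahlfors, L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem[BGKR]{BGKR} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, \emph{Semigroup of annuli in Liouville CFT}, arXiv:2403.10914.

\bibitem[BGKRV]{BGKRV} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{The Virasoro structure and the scattering matrix for Liouville conformal field theory}, Probab. Math. Phys. 5 (2024), 269--320.

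\bibitem[BGKRX]{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, \emph{Virasoro conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540.

\bibitem[BP]{BP} N. Berestycki, E. Powell, \emph{Gaussian free field and Liouville quantum gravity}, Cambridge Univ. Press, 2026.

\bibitem[Bo]{Bo} V. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.

\bibitem[CDIT]{CDIT} S. Carpi, S. Del Vecchio, S. Iovieno, Y. Tanimoto, \emph{Positive energy representations of Sobolev diffeomorphism groups of the circle}, Anal. Math. Phys. 11 (2021).

\bibitem[DKRV]{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. 342 (2016), 869--907.

\bibitem[FS]{FS} S. Fan, J. Sung, \emph{Quasi-invariance for SLE welding measures}, arXiv:2502.15669.

\bibitem[FH]{FH} C. Fewster, S. Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. 17 (2005), 577--612.

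\bibitem[FBZ]{FBZ} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[GW]{GW} R. Goodman, N. Wallach, \emph{Projective unitary positive-energy representations of ${\rm Diff}(S^1)$}, J. Funct. Anal. 63 (1985), 299--321.

\bibitem[GKRV1]{GKRV1} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. 233 (2024), 33--194.

\bibitem[GKRV2]{GKRV2} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.

\bibitem[GRV]{GRV} C. Guillarmou, R. Rhodes, V. Vargas, \emph{Polyakov's formulation of $2d$ bosonic string theory}, Publ. Math. IH\'ES 130 (2019), 111--185.

\bibitem[GRW]{GRW} C. Guillarmou, R. Rhodes, B. Wu, \emph{Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II}, arXiv:2610.03539.

\bibitem[HT]{HT} A. Henriques, J. Tener, \emph{Integrating positive energy representations of the Virasoro algebra}, arXiv:2506.08684.

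\bibitem[LM]{LM} Y. Luo, S. Maibach, \emph{Two-loop Loewner potentials}, arXiv:2411.02232.

\bibitem[MS]{MS} O. Martio, J. Sarvas, \emph{Injectivity theorems in plane and space}, Ann. Acad. Sci. Fenn. Ser. A I Math. 4 (1979), 383--401.

\bibitem[Ne1]{Ner1} Yu. Neretin, \emph{Holomorphic extensions of representations of the group of diffeomorphisms of the circle}, Math. USSR-Sb. 67 (1990), 75--97.

\bibitem[Ne2]{Ner2} Yu. Neretin, \emph{The group of diffeomorphisms of the circle: reproducing kernels and analogs of spherical functions}, arXiv:1601.02148.

\bibitem[Pol]{Pol} A. Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981), 207--210.

\bibitem[Pom]{Pom} Ch. Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem[RSS]{RSS} D. Radnell, E. Schippers, W. Staubach, \emph{Quasiconformal Teichm\"uller theory as an analytical foundation for two-dimensional conformal field theory}, arXiv:1605.00449.

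\bibitem[Se]{Seg} G. Segal, \emph{The definition of conformal field theory}, in Differential geometrical methods in theoretical physics (Como, 1987), Kluwer, 1988, 165--171.

\bibitem[Sh]{Sh} Y. Shen, \emph{Weil--Petersson Teichm\"uller space}, Amer. J. Math. 140 (2018), 1041--1074.

\bibitem[Sl]{Sl} Z. S{\l}odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991), 347--355.

\bibitem[TT]{TT} L. Takhtajan, L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006), no. 861.

\bibitem[TL]{TL} V. Toledano Laredo, \emph{Integrating unitary representations of infinite-dimensional Lie groups}, J. Funct. Anal. 161 (1999), 478--508.

\bibitem[VW]{VW} F. Viklund, Y. Wang, \emph{The Loewner--Kufarev energy and foliations by Weil--Petersson quasicircles}, arXiv:2012.05771.

\bibitem[Wa]{Wa} Y. Wang, \emph{Equivalent descriptions of the Loewner energy}, Invent. Math. 218 (2019), 573--621.

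\bibitem[XX]{XX} Y. Xiao, Y. Xie, \emph{Segal's semigroup, Virasoro structure, and Ward identities in compactified imaginary Liouville theory}, arXiv:2610.22170.

\end{thebibliography}
\end{document}
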